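\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\U{\mathcal U}
\def\W{\mathcal W}
\def\f{\varphi}
\def\e{\varepsilon}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\hdim}{top}
\numberwithin{equation}{section}

\title{Radial Combings and Asymptotic Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
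Let $G$ be a CAT(0) group, an automatic group, or a group acting properly and coboundedly on an injective metric space. We show that the asymptotic dimension of $G$, if finite, is the largest $n$ with $H^n(G;\ZZ G)\neq 0$. In particular $\asdim (W)=\vcd (W)$ for every Coxeter group $W$, and $\asdim (G)=\dim (\partial Y)+1$ for every infinite group $G$ acting geometrically on a CAT(0) cube complex $Y$. We also obtain the Morita formula $\asdim(G\times\ZZ)=\asdim (G)+1$ for all CAT(0) groups and all automatic groups.
\end{abstract}

\maketitle

\section{Introduction}

Asymptotic dimension was introduced by Gromov \cite{Gr} as the large scale counterpart of covering dimension. It is now known to be finite for many of the groups that occur in geometry. Much less is known about its value. Upper bounds come from explicit covers, lower bounds come from cohomology, and the two often fail to meet.

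One way to approach the value is to carry theorems of classical dimension theory over to the large scale. This has been done for the Hurewicz theorems on maps that lower dimension \cite{BD1} and on maps that raise it \cite{MV,AV}; the sharp raising theorem of Austin and Virk is proved on the Higson corona. The classical theorem that \emph{computes} dimension is due to Alexandroff: a finite-dimensional compact space has dimension equal to its integral cohomological dimension. For a group $G$ the relevant cohomological invariant is
$$
\hdim(G)=\sup\{n\mid H^n(G;\ZZ G)\neq 0\}.
$$
If $G$ is of type $FP_\infty$ and has finite virtual cohomological dimension, then $\hdim(G)=\vcd(G)$ \cite[Chapter VIII]{Br}. It is a long-standing question whether the asymptotic dimension of such a group, when finite, equals its virtual cohomological dimension; see \cite{BD2,Dr4}. The inequality $\vcd(G)\le\asdim(G)$ is known \cite{Dr4,Ma}. Equality is known for hyperbolic groups.

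\begin{Theorem}[\cite{BL,BM}]
If $G$ is an infinite hyperbolic group, then
$$\asdim(G)=\dim(\partial G)+1=\hdim(G).$$
\end{Theorem}

The proof of the first equality rests on the self-similarity of the boundary, which is lost in the presence of flats. For right-angled Coxeter groups \cite{Dr3}, and more generally for cocompactly cubulated groups \cite{Wr}, the general upper bound is the dimension of the cube complex, and this may exceed $\hdim(G)$. There are also two reasons for caution. Finiteness cannot be omitted from the question, since fundamental groups of closed aspherical manifolds may contain expanders \cite{Sa}. Furthermore, Dranishnikov \cite{Dr4} constructed a metric space $X$ of bounded geometry with $\asdim(X\times\RR)=\asdim(X)<\infty$, whose asymptotic dimension is not detected by coarse cohomology.

In this paper we answer the question for the main classes of non-positively curved groups.

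\begin{Theorem}\label{Main}
Let $G$ be a finitely generated group which has a radial combing (Definition \ref{DefRadial}). For example, let $G$ be a CAT(0) group, an automatic group, or a group acting properly and coboundedly on an injective metric space. If $\asdim(G)<\infty$, then
$$\asdim(G)=\hdim(G).$$
\end{Theorem}

Whether every CAT(0) group has finite asymptotic dimension is a separate problem, which we do not settle. The following consequences need no finiteness hypothesis.

\begin{Corollary}\label{MainCor}\leavevmode
\begin{enumerate}
\item $\asdim(W)=\vcd(W)$ for every finitely generated Coxeter group $W$.
\item $\asdim(G)=\dim(\partial Y)+1$ for every infinite group $G$ acting geometrically on a CAT(0) cube complex $Y$.
\item $\asdim(G)=\hdim(G)$ for every hierarchically hyperbolic group $G$.
\item $\asdim(G\times \ZZ)=\asdim(G)+1$ for every CAT(0) group and every automatic group $G$.
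\end{enumerate}
\end{Corollary}

The proof starts from the approach of Dranishnikov \cite{Dr4}, who expressed finite asymptotic dimension through \emph{bounded} integral cochains. To lower the multiplicity of a cover one has to write an obstruction cocycle as the coboundary of an integral cochain whose values are bounded independently of the scale. Ordinary cohomology gives no such bound, and this is what goes wrong in his example. We obtain the bound from the combing. The main step, Proposition \ref{Small}, says that an $\RR/\ZZ$-valued cocycle of top degree is cohomologous to a uniformly small one, with control on supports. To prove it we push the cocycle onto a sparse family of spheres, lift it there to a real cocycle, and spread the lift along the combing lines.

\section{Preliminary Definitions}

Finitely generated groups carry a word metric, and $\NN=\{0,1,2,\ldots\}$. The closed $r$-neighborhood of a point or a subset $A$ of a metric space $X$ is denoted by $N(A,r)$. A family of subsets is \textbf{$r$-disjoint} if distinct members are at distance greater than $r$.

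\begin{Definition}
We say that $\asdim(X)\le m$ if for every $r$ the space $X$ is covered by $m+1$ uniformly bounded $r$-disjoint families. Equivalently \cite{BD2}, for every $\lambda$ there is a uniformly bounded cover of multiplicity at most $m+1$ such that each ball of radius $\lambda$ lies in one of its members.
\end{Definition}

A \textbf{$k$-simplex} of $X$ is a tuple $\sigma=(x_0,\ldots,x_k)\in X^{k+1}$. It is \textbf{$r$-small} if its vertices are at pairwise distance at most $r$, and it \textbf{lies in} $A$ if all its vertices do. Let $C_k$ be the free abelian group on the $k$-simplices, with the usual boundary $\partial$ and augmentation. Thus chains always have integer coefficients. A \textbf{$k$-cochain} is a function $\gamma\colon X^{k+1}\to\RR$, extended linearly to $C_k$, and $\delta\gamma=\gamma\circ\partial$. A cochain is \textbf{integral} if its values are integers. We write $a\equiv b$ if $a-b\in\ZZ$.

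We use two standard operators. The \textbf{cone} $x*(x_0,\ldots,x_k)=(x,x_0,\ldots,x_k)$ satisfies $\partial(x*\sigma)=\sigma-x*\partial\sigma$ for $k\geq1$. The \textbf{prism} from a map $u$ to a map $v$ is
$$
P(x_0,\ldots,x_k)=\sum_{i=0}^k(-1)^i\big(u(x_0),\ldots,u(x_i),v(x_i),\ldots,v(x_k)\big),
$$
and it satisfies $\partial P+P\partial=v-u$ on chains.

\begin{Definition}\label{DefControl}
A homomorphism $F\colon C_k\to C_l$ is \textbf{$s$-controlled at} the simplex $\sigma=(x_0,\ldots,x_k)$ if $F\sigma$ is a combination of simplices lying in $N(x_0,s)$ and the absolute values of its coefficients have sum at most $s$. It is \textbf{controlled} if for every $r$ there is $s$ such that $F$ is $s$-controlled at all $r$-small simplices. A graded homomorphism is controlled if it is controlled in each degree.
\end{Definition}

The boundary operator is controlled, and so are sums and compositions of controlled homomorphisms.

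\begin{Definition}\label{DefCdim}
We say that $\cdim(X)\le d$ if there is a controlled homomorphism $H\colon C_*\to C_{*+1}$ for which the chain map $\f=1-\partial H-H\partial$ vanishes in all degrees greater than $d$.
\end{Definition}

This is a variant, with bounds on the coefficients, of the coarse cohomological dimension of Margolis \cite{Ma}. We compute it for groups in Proposition \ref{GroupCdim}.

\section{Radial combings}

In this section we describe the combings that we use. They are synchronous combings along which time can be read off from position. The coherent combings of Engel and Wulff \cite{EW} are a closely related notion.

\begin{Definition}\label{DefRadial}
A \textbf{radial combing} of a metric space $X$ consists of a point $o\in X$, a function $h\colon X\to\NN$ and maps $\pi_j\colon X\to X$, $j\in\NN$, with the following properties.
\begin{enumerate}
\item[(R1)] $\pi_0(x)=o$ for all $x$, and $\pi_j(x)=x$ whenever $j\ge h(x)$.
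\item[(R2)] For every $r$ there is $r'$ such that $d(x,y)\le r$ and $|i-j|\le 1$ imply $|h(x)-h(y)|\le r'$ and $d(\pi_i(x),\pi_j(y))\le r'$.
\item[(R3)] There is $L\in\NN$ such that $|h(\pi_j(x))-j|\le L$ whenever $j\le h(x)$.
\end{enumerate}
The sets $A(a,b)=\{x\in X\mid a\le h(x)\le b\}$, $a,b\in\ZZ$, are called \textbf{slabs}.
\end{Definition}

If $r'$ is provided by (R2) for some $r\geq 0$, then
\begin{equation}\label{Displacement}
d(x,\pi_j(x))\le (h(x)-j)\,r' \qquad\text{for } j\le h(x).
\end{equation}

\begin{Remark}\label{Invariance}
It suffices to have the equalities in (R1) up to a uniformly bounded distance. Indeed, increase $h$ by one on $X\setminus\{o\}$, put $h(o)=0$, and redefine $\pi_j(x)$ where (R1) prescribes it. All changes are uniformly bounded, so (R2) and (R3) persist. It follows that having a radial combing is a coarse invariant: if $u\colon X\to Y$ and $v\colon Y\to X$ are mutually inverse coarse equivalences, then a radial combing of $Y$ gives the data $h u$ and $v\pi_j u$ on $X$.
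\end{Remark}

\begin{Proposition}\label{Examples}
The following groups have radial combings:
\begin{enumerate}
\item groups acting properly and coboundedly by isometries on a CAT(0) space or on an injective metric space;
\item automatic groups.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) By the \v Svarc--Milnor lemma and Remark \ref{Invariance} it is enough to comb the space $Y$ on which the group acts. Fix $o\in Y$. There are constant speed geodesics $\sigma_x\colon[0,1]\to Y$ from $o$ to $x$ such that $d(\sigma_x(t),\sigma_y(t))\le d(x,y)$ for all $x,y,t$. This is convexity of the metric in the CAT(0) case, and \cite[Proposition 3.8]{La} in the injective case. Put $h(x)=\lceil d(o,x)\rceil$, and let $\pi_j(x)$ be the point of $\sigma_x$ at distance $\min\{j,d(o,x)\}$ from $o$. Then (R1) and (R3) are clear, and $d(\pi_i(x),\pi_j(y))\le 3d(x,y)+|i-j|$ gives (R2).

(2) Take an automatic structure in which each element $x$ has a unique representative $w_x$ \cite[Theorem 2.5.1]{E}. Let $h(x)$ be the length of $w_x$, and let $\pi_j(x)$ be the element represented by the prefix of $w_x$ of length $\min\{j,h(x)\}$. The fellow traveller property and the bounded length difference lemma \cite[Section 2.3]{E} give (R2). The language is regular, so each prefix of length $j$ of an accepted word becomes an accepted word after a suffix of bounded length is appended. By uniqueness, $\pi_j(x)$ is at bounded distance from an element $y$ for which $|h(y)-j|$ is bounded. Together with (R2) this gives (R3). Finally, Remark \ref{Invariance} takes care of (R1).
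\end{proof}

A radial combing of a group is in particular a bounded synchronous combing. Hence a group with a radial combing is of type $FP_\infty$ (\cite{Al}, \cite[Section 10.2]{E}).

\section{Cochains on a radially combed space}

Throughout this section $X$ is a metric space with a radial combing and $\cdim(X)\le d$, where $d\ge1$. We fix $H$ and $\f$ as in Definition \ref{DefCdim}. We first show that slabs behave as if they had dimension $d-1$. We then use this to make cocycles small and to find bounded primitives.

\begin{Lemma}\label{Slab}
Let $k\ge d$. For all $r,w\in\NN$ there is $s$ such that for every $a\in\ZZ$ some homomorphism $F\colon C_{k-1}\to C_k$ has the following properties:
\begin{enumerate}
\item $F$ is $s$-controlled at every $r$-small $(k-1)$-simplex lying in $A(a,a+w)$;
\item $\sigma-F\partial\sigma$ is a boundary for every $r$-small $k$-simplex $\sigma$ lying in $A(a,a+w)$.
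\end{enumerate}
\end{Lemma}

\begin{proof}
Let $r'\ge r$ be given by (R2). Choose $s_0$ so that $\f$ and $H$ are $s_0$-controlled at all $r'$-small simplices of dimension at most $k$. Choose $u\in\NN$ so that $d(x,y)\le s_0$ implies $|h(x)-h(y)|\le u$. Put $i=a-2u-L-1$.

If $i<0$, then by \eqref{Displacement} the slab lies in $N(o,(2u+L+w)r')$. In this case the cone $F\tau=o*\tau$ has both properties.

Suppose $i\ge0$. Let $P_j$ be the prism from $\pi_j$ to $\pi_{j+1}$ and put $D=\sum_{j=i}^{a+w-1}P_j$. The operator $D$ takes $r$-small simplices to combinations of $r'$-small simplices, and $\partial D+D\partial=1-\pi_i$ on chains lying in the slab. Let $\sigma$ be an $r$-small $k$-simplex in the slab. As $k+1>d$ we have $\f D\sigma=0$, and therefore
$$
\f\sigma-\f\pi_i\sigma=\f D\partial\sigma .
$$
All vertices of $\f\sigma$ satisfy $h\ge a-u$. By (R3) all vertices of $\f\pi_i\sigma$ satisfy $h\le i+L+u<a-u$. Let $\chi\colon C_k\to C_k$ be the projection that keeps exactly those simplices whose first vertex satisfies $h\ge a-u$. Applying $\chi$ to the last equation we get $\f\sigma=\chi\f D\partial\sigma$. Thus
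$$
\sigma=\f\sigma+H\partial\sigma+\partial H\sigma=(\chi\f D+H)\partial\sigma+\partial H\sigma,
$$
and $F=\chi\f D+H$ satisfies (2). The number of prisms in $D$ is $w+2u+L+1$, which does not depend on $a$. So (1) follows from \eqref{Displacement} and the choice of $s_0$.
\end{proof}

\subsection{Making cocycles small}

The next proposition is the core of the argument.

\begin{Proposition}\label{Small}
Let $k\ge d$. For all $r\in\NN$ and $\e>0$ there is $s$ with the following property. For every $k$-cochain $\gamma$ such that $\delta\gamma$ is integral, there is a $(k-1)$-cochain $\theta$ such that:
\begin{enumerate}
\item $\gamma(\sigma)-\delta\theta(\sigma)$ is within $\e$ of an integer for every $r$-small $k$-simplex $\sigma$;
\item $\theta(x_0,\ldots,x_{k-1})=0$ whenever $\gamma$ vanishes on all simplices lying in $N(x_0,s)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We choose the constants in the following order. The point is that $K$ is chosen before $T$.
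\begin{itemize}
\item Let $r_1\ge\max\{r,L\}$ be an integer which serves as $r'$ in (R2).
\item Apply Lemma \ref{Slab} to $r_1$-small simplices in the thin slabs $A(j-r_1,j+r_1)$. This gives a constant $s_1$ and operators $F_j$. Put $K=1+(k+1)s_1$.
\item Let $r_2\ge\max\{r_1,2s_1\}$ be an integer such that the $s_1$-neighborhood of $A(j-r_1,j+r_1)$ is contained in $A(j-r_2,j+r_2)$ for all $j$.
\item Let $T>r_1$ be an integer with $Kr_1/(T-r_1)\le\e$.
\item Apply Lemma \ref{Slab} to $r_2$-small simplices in the thick slabs $A(j-r_2,j+T+r_2)$. This gives a constant $s_2$ and operators $\widehat F_j$.
\end{itemize}
From now on $j$ ranges over $0,T,2T,\ldots$

\emph{Step 1: primitives modulo $\ZZ$.} Put $\theta_j=\gamma\circ\widehat F_j$. Since $\gamma$ takes integer values on boundaries, Lemma \ref{Slab}(2) gives
\begin{equation}\label{Primitive}
\gamma\equiv\delta\theta_j\quad\text{on $r_2$-small simplices in } A(j-r_2,j+T+r_2).
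\end{equation}

\emph{Step 2: lifting the differences.} For $j\ge T$ let $\eta_j$ be the fractional part of $\theta_{j-T}-\theta_j$, so that $0\le\eta_j<1$. Then $|\delta\eta_j|\le k+1$. By \eqref{Primitive}, $\delta\eta_j$ takes integer values on $r_2$-small simplices in $A(j-r_2,j+r_2)$. Define
$$
\zeta_j=\eta_j-(\delta\eta_j)\circ F_j \quad (j\ge T),\qquad \zeta_0=0.
$$
We claim that on $r_1$-small simplices in $A(j-r_1,j+r_1)$ we have
\begin{equation}\label{Lift}
|\zeta_j|\le K,\qquad \delta\zeta_j=0,\qquad \zeta_j\equiv\theta_{j-T}-\theta_j \ \text{ if } j\ge T.
\end{equation}
The bound holds because $F_j$ is $s_1$-controlled. Next, $\delta\zeta_j(\sigma)=\delta\eta_j(\sigma-F_j\partial\sigma)$ vanishes by Lemma \ref{Slab}(2). Finally, for $\tau$ as in the claim, $F_j\tau$ consists of $r_2$-small simplices in $A(j-r_2,j+r_2)$, so $\delta\eta_j(F_j\tau)$ is an integer.

\emph{Step 3: spreading along the combing.} Let $B_j=A(j-r_1,j+T)$. By (R1), (R2) and (R3), the map $\pi_j$ takes $r$-small simplices in $B_j$ to $r_1$-small simplices in $A(j-r_1,j+r_1)$. Define $\rho_j\colon X\to[0,1]$ to be $1$ where $h\le j$, to be $0$ where $h\ge j+T-r_1$, and to be affine in $h$ in between. For $\tau=(x_0,\ldots,x_{k-1})$ put
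$$
\theta'_j(\tau)=\theta_j(\tau)+\rho_j(x_0)\,\zeta_j(\pi_j\tau).
$$
If $\sigma=(x_0,\ldots,x_k)$ is $r$-small and lies in $B_j$, then $\delta\zeta_j(\pi_j\sigma)=0$ by \eqref{Lift}. Hence
$$
\delta\theta'_j(\sigma)-\delta\theta_j(\sigma)=\big(\rho_j(x_1)-\rho_j(x_0)\big)\,\zeta_j\big(\pi_j(x_1),\ldots,\pi_j(x_k)\big).
$$
The right hand side has absolute value at most $Kr_1/(T-r_1)\le\e$. By \eqref{Primitive}, $\gamma(\sigma)-\delta\theta_j'(\sigma)$ is within $\e$ of an integer.

\emph{Step 4: gluing.} Only consecutive sets $B_j$ intersect, and $B_{j-T}\cap B_j=A(j-r_1,j)$. On this intersection $\rho_{j-T}=0$, $\rho_j=1$ and $\pi_j$ is the identity. So on $r$-small simplices lying there, \eqref{Lift} gives
$$
\theta'_j=\theta_j+\zeta_j\equiv\theta_{j-T}=\theta'_{j-T}.
$$
As $h$ varies by at most $r_1$ on an $r$-small simplex, every such simplex lies in some $B_j$. For an $r$-small $(k-1)$-simplex $\tau$ choose such a $j$ and put $\theta(\tau)=\theta'_j(\tau)$. Put $\theta=0$ on all other simplices. If an $r$-small $k$-simplex lies in $B_j$, then $\theta\equiv\theta'_j$ on all its faces, so (1) follows from Step 3.

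It remains to check (2). Let $\tau$ be $r$-small and lie in $B_j$. By \eqref{Displacement}, each vertex of $\tau$ is moved at most $Tr_1$ by $\pi_j$. The number $\theta'_j(\tau)$ is computed from values of $\theta_j$ and $\theta_{j-T}$ on simplices lying in $N(x_0,Tr_1+r_1+s_1)$, at which the corresponding operators $\widehat F_j$ and $\widehat F_{j-T}$ are $s_2$-controlled. It is zero if all these values are zero. Hence (2) holds with $s=Tr_1+r_1+s_1+s_2$.
\end{proof}

\subsection{Bounded primitives}

Fix $m>d$. Let $\Delta\subset\RR^{m+1}$ be the standard simplex, with vertices $e_0,\ldots,e_m$ and the $\ell^1$-metric. A \textbf{coloring} is a partition $X=W_0\sqcup\dots\sqcup W_m$. It defines a map $\ell\colon X\to\Delta$, equal to $e_i$ on $W_i$, and an integral $m$-cochain
$$
c(x_0,\ldots,x_m)=\det\big(\ell(x_0),\ldots,\ell(x_m)\big).
$$
In the next proposition it is essential that the bound in (2) does not depend on $r$.

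\begin{Proposition}\label{Bounded}
For every $r\in\NN$ there is $S_0$ such that for every $S\ge S_0$ and every coloring there is an integral $(m-1)$-cochain $b$ with the following properties:
\begin{enumerate}
\item $\delta b=c$ on $r$-small simplices;
\item $|b|\le 2m+2$;
\item if $b(x_0,\ldots,x_{m-1})\ne0$, then $d(x_0,W_i)\le 2S$ for all $i$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $s$ be given by Proposition \ref{Small} for $k=m-1$, the given $r$, and $\e=1/(m+2)$. Choose $s'$ so that $H$ is $s'$-controlled at all $2(s+r)$-small $(m-1)$-simplices. Choose $S_0\ge s+r+s'$ so large that
$$
s'\big(4(m+1)s'/S_0\big)^m\le1.
$$
Let $S\ge S_0$. The functions $u_i(x)=\max\{0,1-d(x,W_i)/S\}$ have sum at least one. So $t=(u_0,\ldots,u_m)/\sum_i u_i$ is a $2(m+1)/S$-Lipschitz map $X\to\Delta$.

The cochain $\omega(a_0,\ldots,a_m)=\det(a_0,\ldots,a_m)$ on $\Delta$ is a cocycle. Indeed, $\delta\omega(a_0,\ldots,a_{m+1})$ is the determinant of the matrix with columns $(1,a_i)$, whose first row is the sum of the other rows. We have $|\omega|\le1$, and
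$$
|\omega(a_0,\ldots,a_m)|\le\prod_{i=1}^m\|a_i-a_0\|_1 .
$$
Let $c'=\omega\circ t$, which is a cocycle on $X$, and let $P$ be the prism from $t$ to $\ell$. Define
$$
\gamma=\omega\circ P+c'\circ H .
$$
Then $\delta(\omega\circ P)=c-c'$. Since $\f$ vanishes in degree $m$, we also have $\delta(c'\circ H)=c'$. Thus $\delta\gamma=c$, which is integral. On an $r$-small simplex the first summand of $\gamma$ has absolute value at most $m$, and the second at most $1$ by the choice of $S_0$.

Let $\theta$ be given by Proposition \ref{Small}. Replacing $\theta$ by its fractional part preserves both of its properties, so we may assume $0\le\theta<1$. For an $r$-small $(m-1)$-simplex $\tau$ let $b(\tau)$ be the integer within $\e$ of $\gamma(\tau)-\delta\theta(\tau)$. Put $b=0$ on all other simplices.

On an $r$-small $m$-simplex, $\delta b-c$ is an integer of absolute value at most $(m+1)\e<1$. This proves (1). Also $|b|\le(m+1)+m+\e$, which proves (2). Suppose now that $\tau=(x_0,\ldots,x_{m-1})$ is $r$-small and $d(x_0,W_i)>2S$. Then the $i$-th coordinates of $t$ and $\ell$ vanish on $N(x_0,s+r+s')$. Hence $\gamma$ vanishes on all simplices lying in $N(x_0,s+r)$, and so $\theta$ vanishes on all faces of $\tau$. Thus $b(\tau)=0$, which proves (3).
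\end{proof}

\section{Main Results}

We begin with a quantitative form of the Hopf extension theorem. The passage from bounded cochains to Lipschitz maps follows the idea of \cite{Dr4}. Simplicial complexes carry the $\ell^1$-metric in barycentric coordinates, and their vertices are totally ordered.

\begin{Lemma}\label{Hopf}
For every $m\ge2$ there is $C\ge1$ with the following property. Let $Z$ be a simplicial complex of dimension at most $m$, and let $\ell\colon Z\to\Delta$ be a simplicial map. For an $m$-simplex $\sigma$ let $c(\sigma)$ be the degree of $\ell\colon\partial\sigma\to\partial\Delta$. Suppose $c=\delta b$ for an integral simplicial cochain $b$ with $|b|\le2m+2$. Then there is a map $g\colon Z\to\partial\Delta$ which is $C$-Lipschitz on every simplex, and which agrees with $\ell$ on every simplex all of whose $(m-1)$-faces $\tau$ satisfy $b(\tau)=0$.
\end{Lemma}

\begin{proof}
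Put $g=\ell$ on the $(m-2)$-skeleton and on each $(m-1)$-simplex with $b(\tau)=0$. On any other $(m-1)$-simplex $\tau$ choose a piecewise linear map to the sphere $\partial\Delta$ which agrees with $\ell$ on $\partial\tau$ and differs from $\ell$ by $-b(\tau)\in\ZZ=\pi_{m-1}(\partial\Delta)$.

For an $m$-simplex $\sigma$, the degree of $g$ on $\partial\sigma$ is then $c(\sigma)-\delta b(\sigma)=0$. If $b$ vanishes on all faces of $\sigma$, then $c(\sigma)=0$, so $\ell(\sigma)\subset\partial\Delta$ and we put $g=\ell$ on $\sigma$. Otherwise we extend $g$ over $\sigma$ piecewise linearly by Hopf's theorem.

Each choice can be made to depend only on the images under $\ell$ of the ordered vertices and on the values of $b$ on the faces. For a given $m$ there are finitely many such data. So only finitely many piecewise linear maps occur, and we let $C$ bound their Lipschitz constants.
\end{proof}

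The following theorem is the large scale Alexandroff theorem for radially combed spaces.

\begin{Theorem}\label{Alexandroff}
Let $X$ be a metric space with a radial combing, and suppose that $\cdim(X)\le d$, where $d\ge1$. If $\asdim(X)<\infty$, then $\asdim(X)\le d$.
\end{Theorem}

\begin{proof}
Suppose $\asdim(X)\le m$ with $m>d$. It is enough to show that $\asdim(X)\le m-1$. Fix $\lambda>0$. We use two covers of $X$, the second at a much larger scale than the first.

\emph{The first cover.} Let $C$ be the constant of Lemma \ref{Hopf}, and choose $Q>8C(m+1)^2\lambda$. Cover $X$ by uniformly bounded $2Q$-disjoint families $\U_0,\ldots,\U_m$ of nonempty sets. Members of different families are regarded as distinct. At each point at most $m+1$ of the functions $\max\{0,1-d(x,U)/Q\}$ are positive, and their sum is at least one. Dividing by the sum we get a $4(m+1)/Q$-Lipschitz map $p\colon X\to Z$. Here $Z$ is the simplicial complex, of dimension at most $m$, formed by the supports of the points $p(x)$ and their faces.

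Choose a point $x_U\in U$ for each vertex $U$ of $Z$. There is $M\in\NN$ such that $d(x,x_U)\le M$ whenever $U$ is in the support of $p(x)$. So $U\mapsto x_U$ takes the ordered simplices of $Z$ to $2M$-small simplices of $X$.

\emph{The second cover.} Let $S_0$ be given by Proposition \ref{Bounded} for $r=2M$, and let $S=\max\{S_0,M,\lambda\}$. Choose a coloring in which each $W_i$ is the union of a uniformly bounded $7S$-disjoint family $\W_i$. Let $b$ be given by Proposition \ref{Bounded}.

Pull $\ell$, $c$ and $b$ back to $Z$ along $U\mapsto x_U$, and extend $\ell$ simplicially. The hypotheses of Lemma \ref{Hopf} are satisfied, so we obtain $g\colon Z\to\partial\Delta$. Put $f=(f_0,\ldots,f_m)=g\circ p$. We claim that
\begin{gather}
f_i(x)>0\ \Longrightarrow\ d(x,W_i)\le3S, \label{Carrier}\\
d(x,y)\le\lambda\ \Longrightarrow\ \|f(x)-f(y)\|_1<\frac1{m+1}. \label{Lip}
\end{gather}

To prove \eqref{Carrier}, let $\sigma$ be the support of $p(x)$. If $g=\ell$ on $\sigma$, then $x_U\in W_i$ for some vertex $U$ of $\sigma$, and $d(x,W_i)\le M$. Otherwise $b$ is nonzero on an $(m-1)$-face of $\sigma$, and Proposition \ref{Bounded}(3) gives $d(x,W_i)\le M+2S$.

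To prove \eqref{Lip}, note that $\|p(x)-p(y)\|_1<2$. Hence the coordinatewise minimum of $p(x)$ and $p(y)$ is nonzero. Normalize it to a point $z\in Z$. This point lies in both supporting simplices, and is within $\|p(x)-p(y)\|_1$ of both $p(x)$ and $p(y)$. Therefore
$$
\|f(x)-f(y)\|_1\le2C\|p(x)-p(y)\|_1\le \frac{8C(m+1)\lambda}{Q}<\frac1{m+1}.
$$

\emph{The new cover.} For $W\in\W_i$ put
$$
O_W=\{x\in N(W,3S)\mid f_i(x)>0\}.
$$
These sets are uniformly bounded, and those belonging to the same $i$ are disjoint. Since $f(x)\in\partial\Delta$, at most $m$ coordinates of $f(x)$ are positive. So the multiplicity is at most $m$.

Given $x\in X$, choose $i$ with $f_i(x)\ge1/(m+1)$. By \eqref{Lip}, $f_i$ is positive on $N(x,\lambda)$. By \eqref{Carrier}, each point of this ball is within $3S$ of a member of $\W_i$. That member is the same for all points of the ball, because $6S+\lambda\le7S$. Hence $N(x,\lambda)$ lies in one of the sets $O_W$. As $\lambda$ was arbitrary, $\asdim(X)\le m-1$.
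\end{proof}

\subsection{The asymptotic dimension of groups with a radial combing}

To apply Theorem \ref{Alexandroff} we have to compare $\cdim(G)$ with $H^*(G;\ZZ G)$. The first part of the next proposition is the known lower bound for asymptotic dimension (compare \cite{Dr4,Ma}). We include the proof because the second part uses the same construction.

\begin{Proposition}\label{GroupCdim}
Let $G$ be a group of type $FP_\infty$ with $\asdim(G)=m<\infty$.
\begin{enumerate}
\item $H^n(G;\ZZ G)=0$ for all $n>m$.
\item If $d\ge0$ and $H^n(G;\ZZ G)=0$ for all $n>d$, then $\cdim(G)\le d$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $E_*$ be a resolution of $\ZZ$ by finitely generated free $\ZZ G$-modules. Fix a $\ZZ G$-basis of each $E_n$. Its translates $xv$, $x\in G$, form a $\ZZ$-basis, and we call $x$ the position of $xv$. The groups $H^*(G;\ZZ G)$ are the cohomology of the complex of finitely supported integer-valued functions on these bases \cite[Section VIII.7]{Br}.

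Definition \ref{DefControl} extends to homomorphisms to and from $E_n$: the position of a basis element plays the role of the vertices of a simplex, and every basis element counts as $0$-small. Equivariant homomorphisms are controlled, because there are finitely many orbits of basis elements of $E_n$ and of $r$-small $n$-simplices. The complex $C_*$ of $G$ is the standard free resolution. So there are equivariant, augmentation preserving, mutually inverse homotopy equivalences $\alpha\colon E_*\to C_*$ and $\beta\colon C_*\to E_*$.

We use the following observation. Any two controlled, augmentation preserving chain maps $\psi,\psi'$ from $E_*$ or $C_*$ to $C_*$ are homotopic through a controlled homotopy. Such a homotopy is defined inductively by
$$
Jv=x*(\psi v-\psi'v-J\partial v),
$$
where $x$ is the position, or the first vertex, of the basis element $v$.

Choose $r$ such that $\alpha(E_{m+1})$ is spanned by $r$-small simplices. Partition $G$ into uniformly bounded sets so that each set of diameter at most $r$ meets at most $m+1$ of them. Let $q\colon G\to G$ send each member of the partition to one of its points. Order $G$ totally, and let $\nu\colon C_*\to C_*$ be the chain map which kills simplices with a repeated vertex and sorts the vertices of the others, with the sign of the permutation. Then $\nu q\alpha$ is controlled and vanishes in degree $m+1$. Redefining it to be zero in higher degrees, we get a controlled, augmentation preserving chain map $\psi\colon E_*\to C_*$ which vanishes in degrees greater than $m$.

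(1) By the observation, $\beta\psi$ is homotopic to $\beta\alpha$, and hence to the identity, through a controlled homotopy. Balls in $G$ are finite, so composition with a controlled homomorphism preserves finite support. Thus the identity of $H^n(G;\ZZ G)$ is zero for $n>m$.

(2) Suppose that $\psi$ vanishes in degrees greater than $n$, where $n>d$. For an $n$-simplex $\sigma$ let $\psi^\sigma(v)$ be the coefficient of $\sigma$ in $\psi v$. Then $\psi^\sigma$ is a cocycle on $E_n$. As $\psi$ is controlled, $\psi^\sigma$ is nonzero only for $\sigma$ of uniformly bounded diameter, its values are uniformly bounded, and its support is within a uniformly bounded distance of $\sigma$. Hence there are only finitely many pairs $(\sigma,\psi^\sigma)$ with $\psi^\sigma\neq0$, up to translation.

Since $H^n(G;\ZZ G)=0$, for these pairs we may write $\psi^\sigma=\xi^\sigma\circ\partial$, where the integer-valued functions $\xi^\sigma$ have uniformly bounded values and are supported within a uniformly bounded distance of $\sigma$. Define $J\colon E_{n-1}\to C_n$ by $Jv=\sum_\sigma\xi^\sigma(v)\sigma$, and put $J=0$ in other degrees. Then $J$ is controlled, and $\psi-\partial J-J\partial$ is an augmentation preserving chain map which vanishes in degrees greater than $n-1$.

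After finitely many steps we may assume that $\psi$ vanishes in degrees greater than $d$. The same is then true of $\f=\psi\beta$. By the observation, $\f$ is homotopic to the identity of $C_*$ through a controlled homotopy. Thus $\cdim(G)\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The listed groups have radial combings by Proposition \ref{Examples}. For a finite group both sides are zero, so assume that $G$ is infinite. The group $G$ is of type $FP_\infty$. Let $d\ge0$ be the least integer such that $H^n(G;\ZZ G)=0$ for all $n>d$. By Proposition \ref{GroupCdim} it exists, $d\le\asdim(G)$, and $\cdim(G)\le d$.

If $d=0$, then $\f$ vanishes in degree one, so the nonzero $0$-chain $\f(x)$ does not depend on $x$. Since $\f$ is controlled, this would make $G$ bounded. Hence $d\ge1$, and $d=\hdim(G)$ by minimality. Theorem \ref{Alexandroff} gives $\asdim(G)\le d$.
\end{proof}

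\subsection{Boundaries, Coxeter groups and the Morita formula}

If an infinite group $G$ acts geometrically on a proper CAT(0) space $Y$, then $\hdim(G)=\dim(\partial Y)+1$. This is the Bestvina--Mess formula for CAT(0) groups \cite{Dr2,GO}. Recall also that the Higson corona $\nu X$ of a proper metric space of finite asymptotic dimension satisfies $\dim(\nu X)=\asdim(X)$ \cite{Dr1,DKU}. Combined with Theorem \ref{Main}, these results give the following.

\begin{Corollary}\label{CAT}
Let an infinite group $G$ act geometrically on a proper CAT(0) space $Y$. Then either $\asdim(G)=\infty$, or
$$
\asdim(G)=\dim(\nu G)=\dim(\partial Y)+1 .
$$
\end{Corollary}

\begin{proof}[Proof of Corollary \ref{MainCor}]
(1) Coxeter groups are CAT(0) and have finite virtual cohomological dimension \cite{Da}. They have finite asymptotic dimension \cite{DJ}. So Theorem \ref{Main} applies.

(2) A finite-dimensional CAT(0) cube complex has finite asymptotic dimension \cite{Wr}. Apply Corollary \ref{CAT}.

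(3) A hierarchically hyperbolic group has finite asymptotic dimension \cite{BHS}, and acts properly and coboundedly on an injective metric space \cite{HHP}. Apply Theorem \ref{Main}.

(4) If $\asdim(G)=\infty$, then both sides are infinite. Otherwise put $d=\asdim(G)=\hdim(G)$. The product inequality \cite{BD2} gives $\asdim(G\times\ZZ)\le d+1$. By the K\"unneth formula
$$
H^{d+1}\big(G\times\ZZ;\ZZ[G\times\ZZ]\big)\cong H^d(G;\ZZ G)\ne0,
$$
so Proposition \ref{GroupCdim}(1) gives the opposite inequality.
\end{proof}

The virtual cohomological dimension of a Coxeter group is determined by its nerve \cite[Section 8.5]{Da}. Therefore so is its asymptotic dimension.

\begin{Corollary}\label{Nerve}
Let $(W,S)$ be a finitely generated Coxeter system. For $T\subset S$ let $\Lambda_T$ be the full subcomplex of the nerve spanned by $S\setminus T$. Then
$$
\asdim(W)=\max\big\{n\mid \widetilde H^{n-1}(\Lambda_T;\ZZ)\ne0\text{ for some $T\subset S$ generating a finite group}\big\}.
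$$
\end{Corollary}

The following example shows how this differs from the bounds given by the dimension of the Davis complex.

\begin{Example}
Let $Z$ be a finite $2$-dimensional simplicial complex with $H^2(Z;\ZZ)=0$ in which some edge lies in two triangles, for instance a triangulated dunce hat. Let $W$ be the right-angled Coxeter group whose nerve is the barycentric subdivision of $Z$. The nerve contains an induced square, so $W$ contains $\ZZ^2$ and is not hyperbolic. The Davis complex has dimension three, and the bounds of \cite{Dr3,Wr} give $\asdim(W)\le3$. However, every subcomplex of the nerve has vanishing second cohomology. Hence $\asdim(W)=2$ by Corollary \ref{Nerve}.
\end{Example}

Apart from providing type $FP_\infty$, the combing was used only in Lemma \ref{Slab} and in Step 3 of Proposition \ref{Small}. We do not know how to replace it in a general group.

\begin{Question}
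Let $G$ be a group of type $FP_\infty$ with $\asdim(G)<\infty$. Is $\asdim(G)=\hdim(G)$? In particular, does this hold for $SL_n(\ZZ)$, $n\geq3$?
\end{Question}

\end{document}
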